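\documentclass[12pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\A}{{\mathcal A}}
\newcommand{\Ab}{\overline{\mathcal A}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\HH}{{\mathfrak H}}
\newcommand{\hl}{\widehat{\lambda}}

\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Td}{Td}
\newcommand{\op}{\CH_{\mathrm{op}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
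\newtheorem{remark}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}

\begin{document}
\title[Localization of tautological classes]{Localization of tautological
classes and the boundary of the Satake compactification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in characteristic zero the class of each boundary stratum of the
Satake compactification of $\A_g$ is, in the rational Chow group, an explicit
multiple of the pushforward of $\lambda_g\lambda_{g-1}\cdots\lambda_{g-k+1}$.
This was conjectured by Ekedahl and van der Geer \cite{EG}, who proved it for
$k\le 2$ and in positive characteristic. We also show that the classes
$\lambda_j$ descend to the rational operational Chow ring of the Satake
compactification.

As applications we determine the tautological module of the Satake
compactification and the tautological rings of the partial toroidal
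compactifications. We then lift the formula to a toroidal compactification, and
prove its analogue for every boundary stratum of a Hilbert--Siegel modular
variety.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The Chern classes $\lambda_1,\ldots,\lambda_g$ of the Hodge bundle are the basic
cycle classes on the moduli stack $\A_g$ of principally polarized abelian
varieties. In the 1970's Mumford \cite{Mum} extended them to a toroidal
compactification $\Ab_g$ and showed that their intersection numbers are
proportional to those on a Lagrangian Grassmannian. Later van der Geer
\cite{Gee1} and Esnault and Viehweg \cite{EV} found all the relations among
these classes in the rational Chow rings of $\A_g$ and $\Ab_g$. The two answers
differ by a single relation: $\lambda_g$ vanishes on $\A_g$ but not on $\Ab_g$.

The class $\lambda_g$ is therefore represented by a cycle on the boundary. For
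$g=1$ the discriminant gives the formula $12\lambda_1=\delta$. Ekedahl and van
der Geer \cite{EG} generalized this by showing that
\begin{equation}\label{eqn.introEG}
\lambda_g=(-1)^g\zeta(1-2g)\,\delta_g
\end{equation}
on the part of $\Ab_g$ where the torus rank is at most one. Here $\delta_g$ is
the class of the locus of products of $\Gm$ with an abelian variety.

Now let $A_g^*=A_g\sqcup A_{g-1}\sqcup\cdots\sqcup A_0$ be the Satake
compactification of the coarse space, and let $q\colon\Ab_g\to A_g^*$ be the
natural map. Equation \eqref{eqn.introEG} expresses the class of $A_{g-1}^*$ as
a multiple of $q_*\lambda_g$. Ekedahl and van der Geer conjectured that all the
strata arise in this way. That is, the suitably normalized class of $A_{g-k}^*$
in the rational Chow group of $A_g^*$ should be
$q_*(\lambda_g\cdots\lambda_{g-k+1})$ divided by a product of $k$ zeta values
(see \cite{EG} and \cite[Conjecture 9.5]{Gee2}). They proved this for $k=1$ and
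$k=2$, and for all $k$ in characteristic $p$ \cite[Theorem 9.6]{Gee2}.

The difficulty is that $A_g^*$ is singular and the Hodge bundle does not extend
to it. In characteristic $p$ there is a substitute. The $\lambda_j$ have
effective representatives which meet the boundary properly, and van der Geer and
Looijenga \cite{GL} used these to lift the $\lambda_j$ to the bivariant Chow ring
of $A_g^*$. In characteristic zero such representatives need not exist
\cite[Remark 2.3]{GL}. Over $\C$ there are lifts to singular cohomology, due to
Charney and Lee \cite{CL} and to Goresky and Pardon \cite{GP}, but they give no
information about rational equivalence.

Our main result (Theorem \ref{thm.main}) is the conjecture in characteristic
zero, for all $g$ and $k$:
\begin{equation}\label{eqn.intromain}
q_*(\lambda_g\lambda_{g-1}\cdots\lambda_{g-k+1})
=\prod_{j=g-k+1}^{g}\frac{|\zeta(1-2j)|}{2}\cdot[A_{g-k}^*]_{\rm st}.
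\end{equation}
Here $[A_h^*]_{\rm st}$ is the image of the fundamental class of the stack
$\Ab_h$. It is $\frac12[A_h^*]$ if $h\ge1$, and the class of a point if $h=0$.

The proof has two parts. The first is a localization theorem for the filtration
of Chow groups by torus rank (Theorem \ref{thm.localization}). It says that
multiplication by $\lambda_{g-r}$ moves a class supported in torus rank at least
$r$ into torus rank at least $r+1$. It rests on van der Geer's vanishing theorem
for the top Chern class, applied to the abelian part of the family over an
arbitrary subvariety of the boundary. The second part is a descent theorem
(Theorem \ref{thm.descent}): in characteristic zero, too, the $\lambda_j$ come
from the rational operational Chow ring of $A_g^*$, compatibly with restriction
to the strata. We obtain this from Kimura's descent criterion \cite{Kim}, so no
representing cycles are needed. The first theorem shows that the two sides of
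\eqref{eqn.intromain} are proportional, and the second gives the constant.

These theorems also describe how the whole tautological ring meets the boundary.
The pushforwards of tautological classes to $A_g^*$ form a free module of rank
one over the tautological ring, and those supported on $A_h^*$ are exactly the
tautological classes of $A_h^*$ (Corollary \ref{cor.module}). On the locus of
torus rank less than $k$ in $\Ab_g$, the only new tautological relation is
$\lambda_g\cdots\lambda_{g-k+1}=0$ (Corollary \ref{cor.partial}). For $k=1$ this
is the theorem of van der Geer mentioned above.

In the last two sections we extend \eqref{eqn.intromain} in two directions.
First, we lift it to $\Ab_g$. If $E$ is any elliptic curve and
$\iota_k\colon\Ab_{g-k}\to\Ab_g$ is the map $B\mapsto E^k\times B$, then
\begin{equation}\label{eqn.introtor}
\lambda_g\cdots\lambda_{g-k+1}
=\prod_{j=g-k+1}^{g}\frac{|\zeta(1-2j)|}{2}\cdot\iota_{k*}[\Ab_{g-k}]
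\end{equation}
on the locus of torus rank at most $k$ (Theorem \ref{thm.toroidal}). This is the
analogue of \eqref{eqn.introEG} in higher rank, and it is the only place where
we use \eqref{eqn.introEG}. Second, we prove a version of \eqref{eqn.intromain}
for the symplectic group over a totally real field, with level structure
(Theorem \ref{thm.hilbert}). There are then many strata of each dimension. We
compare them by the method of Ma \cite{Ma}, who deduced rational equivalences
between cusps from the Manin--Drinfeld theorem, and we find that each stratum
separately is tautological.

We work over $\C$. Extension of scalars is injective on rational Chow groups, so
\eqref{eqn.intromain} then holds over $\Q$, and hence over every field of
characteristic zero. We do not treat Shimura varieties of other types. For
unitary groups, for example, the class which should represent the boundary is
not a top Chern class of a Hodge bundle, and our localization theorem does not
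apply to it.

\subsection{Conventions and notation}
Schemes and stacks are separated and of finite type over $\C$, apart from
spectra of fields and local rings. Stacks are Deligne--Mumford. All Chow groups
have rational coefficients; see \cite{Ful} and \cite{Vis}. On a smooth stack we
do not distinguish between a polynomial in Chern classes and its cap product
with the fundamental class.

If $Y$ is a scheme, $\op^*(Y)$ is the operational Chow ring of
\cite[Chapter 17]{Ful}, formed with rational Chow groups. An element of
$\op^*(Y)$ is zero if it kills $[S]$ for every integral scheme $S$ over $Y$.

\subsubsection{Alterations}
An {\it alteration} of an integral stack $V$ is a proper, surjective,
generically finite morphism $S\to V$ with $S$ a smooth quasi-projective variety.
Alterations exist, and can be chosen to dominate any given one and to realize any
finite extension of its function field. The pushforward of $[S]$ is a nonzero
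multiple of $[V]$.

\subsubsection{Semi-abelian schemes}
A {\it semi-abelian scheme} $\G\to S$ is a smooth separated commutative group
scheme whose fibers are extensions of abelian varieties by tori. The dimension
of the torus in a fiber is its {\it torus rank}, and the quotient by the torus
is its {\it abelian part}. The torus rank is upper semicontinuous on $S$. The
{\it Hodge bundle} $\E_\G$ is the dual of the Lie algebra of $\G$. If $S$ is
normal and integral, every homomorphism between the generic fibers of two
semi-abelian schemes extends uniquely over $S$ \cite[Proposition I.2.7]{FC}.

\section{Compactifications and the tautological ring}\label{s.background}
In this section we recall what we need about the compactifications of $\A_g$,
and prove an algebraic lemma about the tautological ring.

\subsection{Toroidal and Satake compactifications}\label{ss.compact}
Let $\Ab_g$ be the toroidal compactification attached to a smooth admissible
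cone decomposition. It is a smooth proper stack, and the universal abelian
scheme extends to a semi-abelian scheme $\G_g\to\Ab_g$
\cite[Theorem IV.5.7]{FC}. Set $\lambda_j=c_j(\E_{\G_g})$. By convention
$\Ab_0=\Spec\C$.

The Satake compactification $A_g^*$ is a normal projective variety of dimension
$g(g+1)/2$. It is the disjoint union of the coarse spaces $A_h$ for
$0\le h\le g$, and the closure of $A_h$ is $A_h^*$. We write
$i\colon A_h^*\to A_g^*$ for the inclusion. There is a proper surjective
morphism $q\colon\Ab_g\to A_g^*$ which takes a geometric point to the abelian
part of the fiber of $\G_g$, with its principal polarization
\cite[Theorem V.2.3]{FC}. We use the letter $q$ in every genus, and we set
$$[A_h^*]_{\rm st}=q_*[\Ab_h].$$
Since a general principally polarized abelian variety of positive dimension has
two automorphisms, this agrees with the notation of the introduction.

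\subsection{The tautological ring}
Let $R_g$ be the quotient of the graded polynomial ring
$\Q[\lambda_1,\ldots,\lambda_g]$ by the homogeneous components of the relation
\begin{equation}\label{eqn.mumford}
(1+\lambda_1+\cdots+\lambda_g)(1-\lambda_1+\cdots+(-1)^g\lambda_g)=1.
\end{equation}
This is the rational cohomology ring of the Lagrangian Grassmannian. The $2^g$
squarefree monomials form a basis. If $\langle P\rangle_g$ denotes the
coefficient of $\lambda_1\cdots\lambda_g$ in $P$, then the pairing
$\langle PQ\rangle_g$ is perfect.

The relation \eqref{eqn.mumford} holds in $\CH^*(\Ab_g)$ by \cite{EV}. The
proportionality theorem and Siegel's volume formula give
\begin{equation}\label{eqn.volume}
\deg_{\Ab_g}(\lambda_1\cdots\lambda_g)=\gamma_1\cdots\gamma_g,
\qquad\text{where }\ \gamma_j=\frac{|\zeta(1-2j)|}{2};
\end{equation}
see \cite{Gee1} or \cite{CMOP}. For instance $\gamma_1=1/24$ and
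$\gamma_2=1/240$. It follows that $R_g$ is a subring of $\CH^*(\Ab_g)$.

For $0\le k\le g$ put
$$u_{g,k}=\lambda_g\lambda_{g-1}\cdots\lambda_{g-k+1},\qquad
\gamma_{g,k}=\gamma_g\gamma_{g-1}\cdots\gamma_{g-k+1},$$
and let $J_k\subset R_g$ be the ideal generated by
$\lambda_{g-k+1},\ldots,\lambda_g$. Clearly $R_g/J_k=R_{g-k}$.

\begin{lemma}\label{lem.algebra}
The annihilator of $J_k$ is $u_{g,k}R_g$. If $P\in R_g$ has image $\overline P$
in $R_{g-k}$, then $\langle u_{g,k}P\rangle_g=\langle\overline P\rangle_{g-k}$.
\end{lemma}

\begin{proof}
We first show by induction on $k$ that $u_{g,k}J_k=0$. This is trivial for
$k=0$. Since $u_{g,k-1}$ divides $u_{g,k}$, we have $u_{g,k}J_{k-1}=0$. The
component of \eqref{eqn.mumford} in degree $2(g-k+1)$ shows that
$\lambda_{g-k+1}^2\in J_{k-1}$. Hence
$u_{g,k}\lambda_{g-k+1}=u_{g,k-1}\lambda_{g-k+1}^2=0$ as well.

Thus $u_{g,k}P$ depends only on $\overline P$, and the second assertion can be
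checked on the squarefree monomials in $\lambda_1,\ldots,\lambda_{g-k}$, where
it is obvious. Multiplication by $u_{g,k}$ takes these monomials to distinct
basis elements, so $u_{g,k}R_g$ has dimension $2^{g-k}$. The annihilator of
$J_k$ is its orthogonal complement under the perfect pairing, so it also has
dimension $\dim R_g/J_k=2^{g-k}$.
\end{proof}

\section{Semi-abelian schemes and their Hodge bundles}\label{s.semiabelian}
The purpose of this section is to prove the localization theorem. Because of the
application in Section \ref{s.hilbert}, we allow real multiplication.

\subsection{Removing the generic torus}
The torus rank of a semi-abelian scheme can jump. The next lemma shows that the
torus in the generic fiber nevertheless contributes a trivial bundle over the
whole base (compare \cite[Section I.2]{FC}).

\begin{lemma}\label{lem.exact}
Let $S$ be a smooth variety with generic point $\eta$. Let $T$ be a split torus
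over $S$ with character group $M$, and let $\G$ and $\B$ be semi-abelian schemes
over $S$. Suppose we are given an exact sequence
\begin{equation}\label{eqn.generic}
0\to T_\eta\to\G_\eta\to\B_\eta\to0.
\end{equation}
Then it extends to a complex $T\to\G\to\B$ which is a short exact sequence on
each closed fiber. In particular there is an exact sequence of vector bundles
\begin{equation}\label{eqn.hodge}
0\to\E_\B\to\E_\G\to M\otimes\OO_S\to0.
\end{equation}
\end{lemma}

\begin{proof}
Since $S$ is normal, the maps extend to homomorphisms $a\colon T\to\G$ and
$b\colon\G\to\B$, and $b\circ a=0$. Let $s$ be a closed point, let $S'$ be the
spectrum of the henselization of $\OO_{S,s}$, and let $\eta'$ be the generic
point of $S'$. If ${\mathcal H}$ is a semi-abelian scheme over $S$ and $n\ge1$,
then ${\mathcal H}[n]$ is \'etale and separated over $S$, because we are in
characteristic zero. Therefore the restriction map
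${\mathcal H}[n](S')\to{\mathcal H}[n](s)$ is bijective, and
${\mathcal H}[n](S')\to{\mathcal H}[n](\eta')$ is injective.

Suppose that $x\in T[n](s)$ and $a(x)=0$. The lift of $x$ to $S'$ is also killed
by $a$, so it vanishes at $\eta'$. Hence $x=0$.

Next suppose that $y\in\G[n](s)$ and $b(y)=0$. The lift $\tilde y$ of $y$ is
killed by $b$, so at $\eta'$ it equals $a(x)$ for some $x\in T[n](\eta')$. The
point $x$ is a tuple of roots of unity, so it extends over $S'$, and then
$\tilde y=a(x)$ on $S'$. Hence $y$ is in the image of $a_s$.

A closed subgroup of a complex semi-abelian variety is the closure of its
torsion points. It follows that $a_s$ is injective and that its image is the
kernel of $b_s$. By counting dimensions, $b_s$ is surjective. Passing to Lie
algebras and dualizing gives \eqref{eqn.hodge}.
\end{proof}

\begin{remark}\label{rem.alteration}
Any semi-abelian scheme $\G$ over an integral stack can be put in this form
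after an alteration, with $\B_\eta$ an abelian variety. First choose an
alteration over which the torus in the generic fiber splits. By Gabber's lemma
\cite{Del}, an abelian variety over the function field of a variety extends to a
semi-abelian scheme after an alteration. Applying this to the abelian part of
the generic fiber produces $\B$. (When the abelian part is principally
polarized, this is just the properness of $\Ab_h$.)
\end{remark}

\subsection{The filtration by torus rank}
Let $K$ be a totally real field of degree $d$, with ring of integers $\OO_K$.
Let $X$ be a stack, and let $\G\to X$ be a semi-abelian scheme of relative
dimension $dg$ with an action of $\OO_K$. The Hodge bundle is a direct sum of
eigenbundles $\E_\sigma$, indexed by the embeddings $\sigma\colon K\to\R$. We
assume that each $\E_\sigma$ has rank $g$, and we put
$$\lambda_{j,\sigma}=c_j(\E_\sigma),\qquad
\Lambda_j=\prod_\sigma\lambda_{j,\sigma}.$$
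If $K=\Q$ then $\Lambda_j=\lambda_j$. The character group of the torus in a
geometric fiber is an $\OO_K$-module, so the torus rank is always divisible
by~$d$.

\begin{definition}
Let $Z^r\subset X$ be the closed locus where the torus rank is at least $dr$.
We denote by $\Fil^r$ the image of $\CH_*(Z^r)$ in $\CH_*(X)$.
\end{definition}

Thus $\Fil^0=\CH_*(X)$ and $\Fil^{g+1}=0$. By the localization sequence,
$\Fil^r$ is the kernel of restriction to $X\smallsetminus Z^r$. It is stable
under Chern classes.

\begin{thm}[Localization]\label{thm.localization}
With the assumptions above:

(a) If $j>g-r$, then $\lambda_{j,\sigma}\cap\Fil^r=0$ for every $\sigma$.

(b) If $0\le r<g$, then $\Lambda_{g-r}\cap\Fil^r\subset\Fil^{r+1}$.

In particular, for $1\le k\le g$,
$$\Lambda_g\Lambda_{g-1}\cdots\Lambda_{g-k+1}\cap\CH_*(X)\subset\Fil^k.$$
\end{thm}

\begin{remark}
For $X=\Ab_g$, the case $r=0$ of (b) is due to van der Geer \cite{Gee1}, and we
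use his Riemann--Roch argument below. The case $r=1$ of (a) is the vanishing of
$\lambda_g$ on the boundary, proved by Canning, Molcho, Oprea and Pandharipande
\cite{CMOP}.
\end{remark}

\begin{proof}
By Remark \ref{rem.alteration}, $\Fil^r$ is spanned by classes $f_*[S]$, where
$f\colon S\to X$ is an alteration of an integral closed substack of $Z^r$, and
where $f^*\G$ fits into a sequence \eqref{eqn.generic} with $\B_\eta$ abelian.
Write $dr'$ for the rank of $T$, so that $r'\ge r$.

The ring $\OO_K$ acts on $T_\eta$ and $\B_\eta$, hence on $T$ and $\B$, and
\eqref{eqn.hodge} is equivariant. Since $M\otimes\Q$ is a $K$-vector space of
dimension $r'$, each eigenbundle of $M\otimes\OO_S$ is trivial of rank $r'$.
Hence the eigenbundle $\E_{\B,\sigma}$ has rank $g-r'$, and
\begin{equation}\label{eqn.samechern}
f^*\lambda_{j,\sigma}=c_j(\E_{\B,\sigma})\quad\text{for all }j.
\end{equation}
This proves (a).

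We now prove (b). If $r'>r$, then $f_*[S]$ is already in $\Fil^{r+1}$. So assume
that $r'=r$, and set $n=d(g-r)>0$. By \eqref{eqn.samechern}, $f^*\Lambda_{g-r}$
is the top Chern class $c_n(\E_\B)$. Let $U=S\smallsetminus f^{-1}(Z^{r+1})$. By
Lemma \ref{lem.exact} the fibers of $\B$ over $U$ have torus rank zero, so
$\pi\colon\B_U\to U$ is an abelian scheme. Its relative tangent bundle is
$\pi^*\E_\B^\vee$. If ${\mathcal V}=R^1\pi_*\OO$, then
$R^m\pi_*\OO=\bigwedge^m{\mathcal V}$. A polarization of $\B_\eta$ extends over
$U$ and, as we are in characteristic zero, identifies ${\mathcal V}$ with
$\E_\B^\vee$. The Grothendieck--Riemann--Roch theorem therefore gives
$$c_n(\E_\B)\Td(\E_\B)^{-1}
=\sum_m(-1)^m\ch\Bigl({\textstyle\bigwedge^m}\E_\B^\vee\Bigr)
=\Td(\E_\B^\vee)\cdot\pi_*1=0$$
in $\CH^*(U)$. Thus $c_n(\E_\B)$ vanishes on $U$, and
$f^*\Lambda_{g-r}\cap[S]$ is supported on $f^{-1}(Z^{r+1})$. Pushing forward by
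$f$ proves (b). The last assertion follows by applying (b) for
$r=0,1,\ldots,k-1$ in turn.
\end{proof}

\section{Descent to the Satake compactification}\label{s.descent}
We now show that the Chern classes of the Hodge bundle act on the Chow groups of
$A_g^*$. The reason is that, as operational classes, they only see the abelian
parts of the fibers.

\begin{lemma}\label{lem.abelianpart}
Let $\G$ and $\G'$ be semi-abelian schemes over a scheme $W$, not necessarily of
the same dimension. Suppose that at every geometric point of $W$ the two fibers
have isomorphic abelian parts. Then $c(\E_\G)=c(\E_{\G'})$ in $\op^*(W)$.
\end{lemma}

\begin{proof}
We must show that the two classes have the same value on $[S]$ for each integral
scheme $S$ over $W$. By the projection formula we may replace $S$ by an
alteration. We may therefore assume that the tori in $\G_\eta$ and $\G'_\eta$
are split, that the two abelian parts are isomorphic over the function field of
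$S$, and that this common abelian part extends to a semi-abelian scheme $\B$
over $S$. By Lemma \ref{lem.exact}, both total Chern classes equal $c(\E_\B)$
on~$S$.
\end{proof}

We use the following theorem of Kimura \cite[Theorem 2.3]{Kim}, in its form with
rational coefficients. If $Y\to W$ is a proper surjective morphism of schemes,
then the sequence
\begin{equation}\label{eqn.kimura}
0\to\op^*(W)\to\op^*(Y)\xrightarrow{\ p_1^*-p_2^*\ }\op^*(Y\times_WY)
\end{equation}
is exact.

\begin{thm}[Descent]\label{thm.descent}
There are unique classes $\hl_j\in\op^j(A_g^*)$ such that
$(q\circ f)^*\hl_j=f^*\lambda_j$ in $\op^*(S)$ for every scheme $S$ and every
morphism $f\colon S\to\Ab_g$. They have the following properties.

(a) If $\alpha\in\CH_*(\Ab_g)$, then
$q_*(\lambda_j\cap\alpha)=\hl_j\cap q_*\alpha$.

(b) The $\hl_j$ satisfy \eqref{eqn.mumford}, so $\CH_*(A_g^*)$ is an
$R_g$-module.

(c) The restriction of $\hl_j$ to $A_h^*$ is the corresponding class of $A_h^*$
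if $j\le h$, and is zero if $j>h$.
\end{thm}

\begin{proof}
Choose an alteration $Y\to\Ab_g$. Then $Y\to A_g^*$ is proper and surjective.
The two projections from $Y\times_{A_g^*}Y$ give two pullbacks of $\G_g$. By the
description of $q$ in Section \ref{ss.compact}, they satisfy the hypothesis of
Lemma \ref{lem.abelianpart}. So by \eqref{eqn.kimura} there is a unique class
$\hl_j$ whose pullback to $Y$ is that of $\lambda_j$.

Given $f\colon S\to\Ab_g$, set $S'=S\times_{A_g^*}Y$. Lemma
\ref{lem.abelianpart} shows that $(q\circ f)^*\hl_j$ and $f^*\lambda_j$ agree on
$S'$. Since $S'\to S$ is proper and surjective, they agree on $S$.

Part (a) follows by writing $\alpha$ as a combination of classes $f_*[S]$ and
using the projection formula. Part (b) holds because \eqref{eqn.mumford} holds
on the smooth variety $Y$ and pullback to $Y$ is injective. For (c), choose an
alteration $Y'\to\Ab_h$. The scheme $Y'\times_{A_g^*}Y$ is proper and surjective
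over $A_h^*$, and Lemma \ref{lem.abelianpart} applies to the pullbacks of $\G_h$
and $\G_g$ to it.
\end{proof}

\begin{remark}
The proof of (c), with $h=g$, shows that the $\hl_j$ do not depend on the cone
decomposition. Looijenga \cite{Loo} showed that the Goresky--Pardon lifts give
rise to nontrivial extensions of Tate structures in $H^*(A_g^*)$. This does not
conflict with Theorem \ref{thm.descent}, since for singular varieties there is
in general no natural map from the operational Chow ring to singular cohomology
\cite{Tot}.
\end{remark}

\section{The boundary formula}\label{s.main}
We can now prove the conjecture of Ekedahl and van der Geer, together with its
extension to all tautological classes of a stratum.

\begin{thm}[Boundary formula]\label{thm.main}
Let $1\le k\le g$ and $h=g-k$. In $\CH_*(A_g^*)$ we have
\begin{equation}\label{eqn.main}
q_*(\lambda_g\lambda_{g-1}\cdots\lambda_{h+1})
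=\prod_{j=h+1}^g\frac{|\zeta(1-2j)|}{2}\cdot i_*[A_h^*]_{\rm st}.
\end{equation}
More generally, if $P\in R_g$ has image $\overline P$ in $R_h$, then
\begin{equation}\label{eqn.mainP}
q_*(u_{g,k}P)=\gamma_{g,k}\cdot i_*q_*\overline P.
\end{equation}
\end{thm}

\begin{proof}
Apply Theorem \ref{thm.localization} to $\G_g\to\Ab_g$, with $K=\Q$. It shows
that $u_{g,k}$ is supported on $Z^k=q^{-1}(A_h^*)$. Hence $q_*u_{g,k}$ lies in
the image of $\CH_*(A_h^*)$. Its dimension is
$$\frac{g(g+1)}2-\sum_{j=h+1}^gj=\frac{h(h+1)}2=\dim A_h^*.$$
Since $A_h^*$ is irreducible, there is a rational number $m$ such that
$$q_*u_{g,k}=m\cdot i_*[A_h^*]_{\rm st}.$$
Now apply the operator $P(\hl_1,\ldots,\hl_g)$ to both sides. By Theorem
\ref{thm.descent}(a) and (c) we obtain
$$q_*(u_{g,k}P)=m\cdot i_*q_*\overline P.$$
To find $m$, take $P=\lambda_1\cdots\lambda_h$ and compare degrees. Equation
\eqref{eqn.volume} gives $\gamma_1\cdots\gamma_g=m\,\gamma_1\cdots\gamma_h$, so
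$m=\gamma_{g,k}$.
\end{proof}

\begin{remark}\label{rem.normalization}
In \cite[Conjecture 9.5]{Gee2} the constant is written as a signed product of
zeta values, with no power of $2$. The power of $2$ depends on how a stratum is
weighted by automorphisms. The class $\delta_g$ in \eqref{eqn.introEG} takes the
automorphism $-1$ of $\Gm$ into account, so its closure pushes forward to
$\frac12[A_{g-1}^*]_{\rm st}$. If the stratum $A_{g-k}^*$ is likewise given the
class $2^{-k}[A_{g-k}^*]_{\rm st}$, the constant in \eqref{eqn.main} becomes
$\prod_{j=h+1}^g(-1)^j\zeta(1-2j)$. Once a weight has been chosen, the constant,
including its sign, is forced by the degree computation in the proof. In terms
of the reduced cycle, the first new case with $h>0$ reads
$$q_*(\lambda_4\lambda_3\lambda_2)=\frac{1}{116121600}\,[A_1^*]
\quad\text{in }\CH_1(A_4^*).$$
\end{remark}

\subsection{The tautological module}
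Following \cite{EG}, we call $T_g=q_*R_g\subset\CH_*(A_g^*)$ the
{\it tautological module}. By Theorem \ref{thm.descent} it is the
$R_g$-submodule generated by the fundamental class.

\begin{cor}\label{cor.module}
The $R_g$-module $T_g$ is free of rank one. If $h=g-k$, then $i_*$ is injective
on $T_h$, and
$$T_g\cap i_*\CH_*(A_h^*)=i_*T_h=q_*(u_{g,k}R_g).$$
\end{cor}

\begin{proof}
Suppose that $P\in R_g$ and $q_*P=0$. By Theorem \ref{thm.descent}(a),
$q_*(PQ)=0$ for all $Q\in R_g$. Taking degrees gives $\langle PQ\rangle_g=0$ for
all $Q$, so $P=0$. This proves the first assertion.

Equation \eqref{eqn.mainP} shows that $i_*T_h=q_*(u_{g,k}R_g)$. This space has
dimension $2^h=\dim T_h$, so $i_*$ is injective on $T_h$. Finally, suppose that
$q_*P$ lies in $i_*\CH_*(A_h^*)$. If $j>h$, then
$q_*(\lambda_jP)=\hl_j\cap q_*P=0$ by Theorem \ref{thm.descent}(c), so
$\lambda_jP=0$. By Lemma \ref{lem.algebra}, $P\in u_{g,k}R_g$.
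\end{proof}

\subsection{Partial compactifications}
The same reasoning applies on $\Ab_g$. For $k=1$ the next result is van der
Geer's description of the tautological ring of $\A_g$, and the argument reduces
to the use of the $\lambda_g$-pairing of \cite{CMOP}.

\begin{cor}\label{cor.partial}
Let $1\le k\le g$, and let ${\mathcal U}_k\subset\Ab_g$ be the open substack
where the torus rank is less than $k$. The subring of $\CH^*({\mathcal U}_k)$
generated by the $\lambda_j$ is $R_g/(\lambda_g\cdots\lambda_{g-k+1})$. Its
dimension is $2^g-2^{g-k}$.
\end{cor}

\begin{proof}
The kernel of $R_g\to\CH^*({\mathcal U}_k)$ is $R_g\cap\Fil^k$. By Theorem
\ref{thm.localization} this ideal contains $u_{g,k}$ and is annihilated by
$J_k$. Now apply Lemma \ref{lem.algebra}.
\end{proof}

\section{The boundary formula on a toroidal compactification}\label{s.toroidal}
The map $q$ has fibers of positive dimension over the boundary, so Theorem
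\ref{thm.main} does not identify the cycle $u_{g,k}$ itself. In this section we
identify it modulo $\Fil^{k+1}$.

We need the theorem of Ekedahl and van der Geer quoted in the introduction. The
locus of torus rank one in $\Ab_g$ parametrizes extensions of principally
polarized abelian varieties of dimension $g-1$ by $\Gm$. The split extensions
form an irreducible closed substack $\Delta_g$ of $\Ab_g\smallsetminus Z^2$, of
the same dimension as $\A_{g-1}$. If $\delta_g$ is its class, then
\eqref{eqn.introEG} holds in $\CH^g(\Ab_g\smallsetminus Z^2)$
\cite[Theorem 1.1]{EG}. We will use only that $\lambda_g$ is a multiple of
$\delta_g$ there.

\subsection{Products with an elliptic curve}
Fix the cone decomposition $\Sigma_g$ which defines $\Ab_g$. The projection
$\Z^g\to\Z^h$ identifies the cone of positive semidefinite forms with rational
radical on $\R^h$ with a face of the corresponding cone for $\R^g$. The cones of
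$\Sigma_g$ lying in this face form a smooth admissible decomposition $\Sigma_h$.
In this section $\Ab_h$ is the compactification defined by $\Sigma_h$.

Fix an elliptic curve $E$. The identity components of the smooth loci of the
cubics in the Hesse pencil form a semi-abelian scheme ${\mathcal E}\to\PP^1$.
Every elliptic curve occurs as a fiber, so we may choose the coordinate so that
${\mathcal E}_0=E$ and ${\mathcal E}_\infty=\Gm$. Let $C\subset\PP^1$ be the open
set where the fiber is an elliptic curve.

\begin{lemma}\label{lem.product}
For $h<g$, the morphism $C\times\A_h\to\A_{h+1}$ given by
$(t,B)\mapsto{\mathcal E}_t\times B$ extends to a morphism
$\mu\colon C\times\Ab_h\to\Ab_{h+1}$, and
$\mu^*\G_{h+1}\simeq{\mathcal E}\times\G_h$.
\end{lemma}

\begin{proof}
We use the extension criterion of \cite[Theorem IV.5.7(5)]{FC}. A semi-abelian
scheme over a normal base, with principally polarized abelian generic fiber,
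defines a morphism to $\Ab_{h+1}$ precisely when, locally for the \'etale
topology, the quadratic forms given by the valuations of its periods lie in a
single cone of $\Sigma_{h+1}$. Over $C$ the factor ${\mathcal E}$ does not
degenerate. Hence the forms attached to ${\mathcal E}\times\G_h$ are those
attached to $\G_h$, pulled back along $\Z^{h+1}\to\Z^h$. Locally they lie in a
cone of $\Sigma_h$, and this is a cone of $\Sigma_{h+1}$. The isomorphism of
semi-abelian schemes extends from $C\times\A_h$ by normality.
\end{proof}

Let $\iota\colon\Ab_h\to\Ab_{h+1}$ be the restriction of $\mu$ to
$\{0\}\times\Ab_h$. Since $\iota^*\G_{h+1}=E\times\G_h$, we have
$\iota^*\lambda_j=\lambda_j$. Let $\iota_k\colon\Ab_{g-k}\to\Ab_g$ be the
composite of $k$ of these maps.

\begin{lemma}\label{lem.degenerate}
(a) For every $r$ we have $\iota_*\Fil^r\subset\Fil^{r+1}$.

(b) The restriction of $\iota_*[\Ab_h]$ to $\Ab_{h+1}\smallsetminus Z^2$ is a
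multiple of $\delta_{h+1}$.
\end{lemma}

\begin{proof}
The diagonal of $\Ab_{h+1}$ is finite, so the graph of $\mu$ is a finite morphism
$C\times\Ab_h\to C\times\Ab_h\times\Ab_{h+1}$. Let $W$ be the normalization of
$\PP^1\times\Ab_h\times\Ab_{h+1}$ in $C\times\Ab_h$. It is a normal proper stack
with projections
$$t\colon W\to\PP^1,\qquad p\colon W\to\Ab_h,\qquad\nu\colon W\to\Ab_{h+1},$$
and $t^{-1}(C)=C\times\Ab_h$. By normality the isomorphism of Lemma
\ref{lem.product} extends to an isomorphism
$\nu^*\G_{h+1}\simeq t^*{\mathcal E}\times p^*\G_h$ over $W$. Hence
\begin{equation}\label{eqn.atinfinity}
\nu^*\G_{h+1}\simeq\Gm\times p^*\G_h\quad\text{over }t^{-1}(\infty).
\end{equation}

Let $V\subset\Ab_h$ be an integral closed substack, and let $\widetilde V$ be the
closure of $C\times V$ in $W$. The fibers of $\widetilde V$ over $0$ and $\infty$
are rationally equivalent, and the first is $\{0\}\times V$. Therefore
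$$\iota_*[V]=\nu_*[\widetilde V_\infty].$$
Since $p(\widetilde V_\infty)\subset V$, Equation \eqref{eqn.atinfinity} shows
that $\nu(\widetilde V_\infty)\subset Z^{r+1}$ whenever $V\subset Z^r$. This
proves (a).

For (b) take $V=\Ab_h$. By \eqref{eqn.atinfinity}, every point of
$\nu(\widetilde V_\infty)$ outside $Z^2$ lies in $\Delta_{h+1}$. As
$\Delta_{h+1}$ is irreducible and has the same dimension as the cycle
$[\widetilde V_\infty]$, the assertion follows.
\end{proof}

\subsection{Statement and proof of the toroidal formula}

\begin{thm}\label{thm.toroidal}
For $1\le k\le g$, we have
\begin{equation}\label{eqn.toroidal}
\lambda_g\cdots\lambda_{g-k+1}\equiv\gamma_{g,k}\cdot\iota_{k*}[\Ab_{g-k}]
\pmod{\Fil^{k+1}}
\end{equation}
in $\CH_*(\Ab_g)$. In particular, the zero-cycle $\lambda_1\cdots\lambda_g$ is
rationally equivalent on $\Ab_g$ to a multiple of the point $E^g$.
\end{thm}

\begin{proof}
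{\em Step 1: $k=1$.} Put $\beta=\lambda_1\cdots\lambda_{g-1}$. Then
$\beta\cap\Fil^2=0$. For $g\ge2$ this follows from Theorem
\ref{thm.localization}(a), and for $g=1$ we have $\Fil^2=0$. On the other hand,
by the projection formula and \eqref{eqn.volume},
$$\deg\bigl(\beta\cap\iota_*[\Ab_{g-1}]\bigr)=\gamma_1\cdots\gamma_{g-1}\ne0.$$
So $\iota_*[\Ab_{g-1}]$ is not in $\Fil^2$, and the multiple in Lemma
\ref{lem.degenerate}(b) is nonzero. By \eqref{eqn.introEG} there is a rational
number $m$ with
$$\lambda_g\equiv m\cdot\iota_*[\Ab_{g-1}]\pmod{\Fil^2}.$$
Multiplying by $\beta$ and taking degrees gives $m=\gamma_g$.

\medskip
{\em Step 2: $k\ge2$.} We use induction on $k$. The product
$\lambda_{g-1}\cdots\lambda_{g-k+1}$ contains the factor $\lambda_{g-1}$, which
kills $\Fil^2$. Multiplying the congruence of Step 1 by this product therefore
gives an equality
$$u_{g,k}=\gamma_g\cdot\iota_*u_{g-1,k-1}$$
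in $\CH_*(\Ab_g)$. By induction,
$$u_{g-1,k-1}\equiv\gamma_{g-1,k-1}\cdot(\iota_{k-1})_*[\Ab_{g-k}]
\pmod{\Fil^k}$$
on $\Ab_{g-1}$. Lemma \ref{lem.degenerate}(a) says that $\iota_*$ takes $\Fil^k$
into $\Fil^{k+1}$, so \eqref{eqn.toroidal} follows. The last assertion is the
case $k=g$, since $\Fil^{g+1}=0$.
\end{proof}

\section{Hilbert--Siegel modular varieties}\label{s.hilbert}
As a further application of the localization theorem, we prove the boundary
formula for the symplectic group over a totally real field.

\subsection{The compactifications}
Let $K$ be totally real of degree $d$, with different ${\mathfrak d}$. Let $\psi$
be the standard symplectic form on $V=K^{2g}$, and let
$L=\OO_K^g\oplus({\mathfrak d}^{-1})^g$. Fix $N\ge3$, and let
$\Gamma\subset\Sp(V)$ be the group of elements which preserve $L$ and act
trivially on $L/NL$. This group is neat, and every congruence subgroup of
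$\Sp(V)$ contains such a group. Set $X=\Gamma\backslash\HH_g^d$, where $\HH_g$ is
the Siegel upper half space.

Let $X^*$ be the Baily--Borel compactification \cite{BB}, let $\overline X$ be a
smooth projective toroidal compactification, and let
$q\colon\overline X\to X^*$ be the natural map. The strata of $X^*$ are indexed
by the finitely many $\Gamma$-orbits of isotropic subspaces $I\subset V$. If
$\dim_KI=k$, the stratum is $X_I=\Gamma_I\backslash\HH_{g-k}^d$, where $\Gamma_I$
is the image in $\Sp(I^\perp/I)$ of the stabilizer of $I$. Let $Y_I$ be the
closure of $X_I$ in $X^*$.

The variety $X$ is a component of a moduli space of abelian varieties with real
multiplication. The universal family extends to a semi-abelian scheme over
$\overline X$ with an action of $\OO_K$, whose torus rank over $X_I$ is
$d\dim_KI$. The eigenbundles $\E_\sigma$ have rank $g$, and they are Mumford's
canonical extensions of the corresponding automorphic bundles on $X$. For these
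facts see \cite[Theorems 6.4.1.1 and 7.2.4.1]{Lan1} and \cite{Lan2}. We are thus
in the setting of Theorem \ref{thm.localization}.

\subsection{Comparison of the strata}
For $K=\Q$ the next result is due to Ma \cite{Ma}. We adapt his argument.

\begin{prop}\label{prop.ma}
If $I$ and $I'$ are isotropic subspaces of the same dimension $k\ge1$, then
$[Y_{I'}]$ is a positive rational multiple of $[Y_I]$ in $\CH_*(X^*)$.
\end{prop}

\begin{proof}
The isotropic $k$-planes which pair perfectly with a given one form a nonempty
open subset of the isotropic Grassmannian. This variety is irreducible and its
$K$-points are dense, so some isotropic $k$-plane pairs perfectly with both $I$
and $I'$. Thus we may assume that $\psi$ pairs $I$ and $I'$ perfectly.

Choose dual bases of $I$ and $I'$, and a symplectic basis of
$V_0=(I\oplus I')^\perp$. These give a homomorphism
$\SL_2(\Q)\times\Sp(V_0)\to\Sp(V)$, with $\SL_2$ acting diagonally on the $k$
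hyperbolic planes. In the resulting coordinates there is an equivariant embedding
$$\HH_1\times\HH_{g-k}^d\to\HH_g^d,\qquad
\bigl(\tau,(Z_\sigma)_\sigma\bigr)\mapsto
\begin{pmatrix}\tau1_k&0\\0&Z_\sigma\end{pmatrix}_\sigma.$$
Choose congruence subgroups $\Gamma_1\subset\SL_2(\Q)$ and
$\Gamma_0\subset\Sp(V_0)$ whose product maps into $\Gamma$. Let $C$ be the
complete modular curve of $\Gamma_1$, and let $X_0^*$ be the Baily--Borel
compactification of $\Gamma_0\backslash\HH_{g-k}^d$. The map of quotients extends
to a morphism $f\colon C\times X_0^*\to X^*$ of Baily--Borel compactifications
\cite{KK}.

Let $x$ and $x'$ be the cusps of $C$ given by the two coordinate lines of
$\Q^2$. As $\tau$ tends to one of them, the image point tends to the point
$(Z_\sigma)$ of the boundary component attached to $I$ or to $I'$ respectively.
So $f$ maps $\{x\}\times X_0^*$ onto $Y_I$ and $\{x'\}\times X_0^*$ onto
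$Y_{I'}$, and both maps are generically finite. By the Manin--Drinfeld theorem
\cite{Man,Dri}, $[x]=[x']$ in the rational Chow group of $C$. Taking the product
with $[X_0^*]$ and applying $f_*$ proves the proposition.
\end{proof}

\subsection{The boundary formula with level structure}
We write $\chi$ for the topological Euler characteristic.

\begin{thm}\label{thm.hilbert}
Let $I\subset V$ be an isotropic subspace of dimension $k\ge1$. In $\CH_*(X^*)$
we have
\begin{equation}\label{eqn.hilbert}
q_*(\Lambda_g\Lambda_{g-1}\cdots\Lambda_{g-k+1})
=\frac{1}{2^{dk}}\left|\frac{\chi(X)}{\chi(X_I)}\right|\cdot[Y_I].
\end{equation}
\end{thm}

\begin{proof}
Put $h=g-k$ and $n=dh(h+1)/2=\dim Y_I$, and let
$u=\Lambda_g\cdots\Lambda_{h+1}$. By Theorem \ref{thm.localization}, $q_*u$ is
supported on the union of the $Y_{I'}$ with $\dim_KI'=k$. It has dimension $n$,
so it is a linear combination of the $[Y_{I'}]$. By Proposition \ref{prop.ma},
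$q_*u=m[Y_I]$ for some rational number $m$.

To compute $m$ we use Mumford's proportionality theorem \cite{Mum}. The compact
dual of $\HH_g^d$ is a product of $d$ Lagrangian Grassmannians. Its cohomology
ring is $R_g^{\otimes d}$ and its Euler characteristic is $2^{dg}$. Extend
$\langle\ \rangle_g$ multiplicatively to $R_g^{\otimes d}$. The theorem says
that for any polynomial $P$ of top degree in the $\lambda_{j,\sigma}$,
\begin{equation}\label{eqn.proportionality}
\deg_{\overline X}P=2^{-dg}\,|\chi(X)|\,\langle P\rangle_g.
\end{equation}
The same formula holds for $X_I$, with $h$ in place of $g$.

Let $\omega=\sum_\sigma\lambda_{1,\sigma}$ be the class of the bundle of modular
forms of parallel weight one. It is pulled back from an ample $\Q$-line bundle on
$X^*$, whose class we also call $\omega$. The Siegel operator identifies the
pullback of this bundle to the Baily--Borel compactification of $X_I$ with the
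corresponding bundle for $X_I$. By \eqref{eqn.proportionality}, and Lemma
\ref{lem.algebra} applied in each of the $d$ factors,
\begin{align*}
\deg(\omega^n\cap q_*u)&=2^{-dg}\,|\chi(X)|\,\langle\omega^n\rangle_h,\\
\deg(\omega^n\cap[Y_I])&=2^{-dh}\,|\chi(X_I)|\,\langle\omega^n\rangle_h.
\end{align*}
The second number is positive because $\omega$ is ample. Dividing the first by
the second gives the value of $m$ in \eqref{eqn.hilbert}.
\end{proof}

\begin{remark}
The orbifold Euler characteristic of $\A_g$ is $\prod_{j=1}^g\zeta(1-2j)$. So the
zeta values in \eqref{eqn.main} are a ratio of Euler characteristics, and
\eqref{eqn.main} and \eqref{eqn.hilbert} have the same form.
\end{remark}

\end{document}
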